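\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}
\newcommand{\eps}{\epsilon}\newcommand{\ii}{\mathrm i}
\newcommand{\cS}{\mathcal S}\newcommand{\cO}{\mathcal O}\newcommand{\cD}{\mathcal D}
\newcommand{\cR}{\mathcal R}\newcommand{\cN}{\mathcal N}\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cK}{\mathcal K}
\newcommand{\cU}{\mathcal U}\newcommand{\kk}{\mathsf k}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
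\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Expanding vortex configurations]{Axi-symmetrization near expanding point vortex configurations for the 2D Euler equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the self-similarly expanding three-vortex solutions of the 2D Euler equation are asymptotically stable. Each point vortex is surrounded by a small, Gevrey smooth cloud of vorticity, and the total circulations satisfy the algebraic relation that makes expansion possible. The solution is global, the vortices follow a self-similar spiral at mutual distances of order $\sqrt t$, and each cloud converges weakly to a profile that is radial about its own vortex. The conclusion for the clouds holds for any number of vortices that separate at this rate. The strain between the vortices decays only like $1/t$. It changes the phase of the mixed vorticity at order one, and we identify this correction.
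\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A planar flow at high Reynolds number often organizes itself into a few concentrated vortices. Two processes then take place together. The centers move approximately according to the point vortex system, and the vorticity around each center is wound into a spiral and becomes radial on average. The second process has been justified nonlinearly for one isolated point vortex by Ionescu and Jia \cite{IJ1}. Here we justify both processes, for all time, near a family of multi-vortex solutions that are not steady in any frame.

\subsection{Nonlinear asymptotic stability of expanding triples}
We identify $\R^2$ with $\mathbb C$, take $t=1$ as the initial time, and consider vorticities
\begin{equation}\label{ansatz}
\sum_{i=1}^N\mu_i(t,\cdot-P_i(t)),\qquad \mu_i=\kappa_i\delta_0+\omega_i,\qquad \gamma_i:=\kappa_i+\int\omega_i\,dx .
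\end{equation}
The regular part is transported by the full velocity, and each vortex moves with the velocity generated by everything else. Smooth, compactly supported data that vanish near the vortices have a unique smooth solution. It continues as long as the vortices stay away from each other and from the support of the regular part \cite{MP,LM}. The circulations $\gamma_i$ are conserved. When all $\omega_i$ vanish we have the point vortex system
\begin{equation}\label{PV}
\dot X_i=\frac{\ii}{2\pi}\sum_{j\ne i}\gamma_j\big/\,\overline{(X_i-X_j)} .
\end{equation}

Three nonzero strengths $\kappa_i^0$ and distinct positions $z_i$ form an \emph{expanding triple} if
\[
\sum_{i<j}\kappa_i^0\kappa_j^0=0,\qquad \sum_{i<j}\kappa_i^0\kappa_j^0|z_i-z_j|^2=0,
\]
and $|X_1-X_2|$ has positive derivative for the corresponding solution of \eqref{PV}. That solution keeps its shape and grows like $\sqrt t$ along a logarithmic spiral \cite{Ar,TT}. The perturbations we consider satisfy, for all multi-indices $\alpha$,
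\begin{equation}\label{data}
\supp\omega_i(1)\subseteq\{1/M\le|x|\le M\},\qquad |\partial^\alpha\omega_i(1)|\le\eps M^{|\alpha|}(|\alpha|!)^{11/10}.
\end{equation}

\begin{theorem}\label{T1}
Let $(\kappa_i^0,z_i)$ be an expanding triple and $M\ge2$. There is $\eps_0>0$ with the following property. Suppose that $\eps\le\eps_0$, $L\ge1/\eps$, that \eqref{data} holds, and that
\[
|\kappa_i-\kappa_i^0|+|P_i(1)/L-z_i|\le\eps,\qquad \gamma_1\gamma_2+\gamma_1\gamma_3+\gamma_2\gamma_3=0 .
\]
Then the solution is global. There are an expanding triple $(\gamma_i,z_i^\infty)$, a point $P_\infty$ and a real number $\varsigma$ such that
\begin{equation}\label{spiral}
P_i(t)=P_\infty+t^{1/2+\ii\varsigma}z_i^\infty+O(t^{-1/2}\log^2t)\qquad\text{as }t\to\infty .
\end{equation}
Each $\omega_i(t)$ converges weakly to a radial function, and all conclusions of Theorem \ref{T2} hold.
\end{theorem}

The relation among the $\gamma_i$ is natural. If it fails, conservation of energy for \eqref{PV} prevents the three distances from growing at comparable rates. By scaling, large $L$ means that the clouds are small compared with the initial triangle.

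\subsection{Inviscid damping and multi-vortex dynamics}
Nonlinear inviscid damping was first proved near the Couette flow by Bedrossian and Masmoudi \cite{BM}. It is now known in a channel \cite{IJ2,HIZ} and near stable monotone shear flows \cite{IJ3,MZ}. Guo and Luo \cite{GL} treat the non-periodic channel at low regularity, by a different mechanism. At the linear level, damping has been established near smooth vortices \cite{BCV} and, recently, near a steady dipole on the torus \cite{DJ}. In all of these works, and in \cite{IJ1}, the reference flow is stationary.

For expanding triples the closest result is due to Zbarsky \cite{Zb}. He showed that three small patches placed near such a configuration remain confined near a self-similar trajectory for all time; see also \cite{IM}. D\'avila, del Pino, Musso and Parmeshwar \cite{DPMP} constructed particular solutions with concentrated vorticity that follow the spiral. These works concern fully desingularized vortices, and they do not describe the relaxation of general perturbations inside the cores. We keep the point masses and obtain such a description. To our knowledge, Theorem \ref{T1} is the first result on nonlinear inviscid damping near a solution with several interacting vortices.

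\subsection{Moving frames and precise results}
Write $x=re^{\ii\vartheta}$ and $\{A,B\}=\nabla^\perp A\cdot\nabla B$. In the frame centered at $P_i$ the equation is
\begin{equation}\label{Eul}
\partial_t\omega_i+\{\Psi_i,\omega_i\}=0,\qquad \Psi_i=\frac{\kappa_i}{2\pi}\log r+G\omega_i+\Theta_i ,
\end{equation}
where, with $g(x,Z)=\log(1+x/Z)-x/Z$,
\[
G\omega=\frac1{2\pi}\int\Big(\log|x-y|+\frac{x\cdot y}{|y|^2}\Big)\omega(y)\,dy,\qquad
\Theta_i=\frac1{2\pi}\sum_{j\ne i}\operatorname{Re}\int g(x,P_i-P_j-y)\,d\mu_j(y).
\]
The terms linear in $x$ account for the motion of the frame. Let $\cA_q=\{2^{-q}/M\le r\le2^qM\}$. Our main result about the clouds holds for every $N$.

\begin{theorem}\label{T2}
Let $N,M,n_0\ge2$ and $c_0>0$. There is $\eps_0>0$ with the following property. Suppose that $\eps\le\eps_0$, $L\ge1/\eps$, $|\kappa_i|\in[1/M,M]$, and that \eqref{data} holds. Suppose that the smooth solution satisfies
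\begin{equation}\label{D}
|P_i(t)-P_j(t)|\ge c_0(L^2+t)^{1/2},\qquad i\ne j,\quad 1\le t<T_*\le\infty .
\end{equation}

(i) (confinement) For $t<T_*$ we have $\supp\omega_i(t)\subseteq\cA_1$. Thus the solution cannot break down while \eqref{D} holds.

(ii) (axi-symmetrization) If $T_*=\infty$, there are radial $\omega_i^\infty\in C^{n_0}$ such that, with $\Psi_i^\infty=\frac{\kappa_i}{2\pi}\log r+G\omega_i^\infty$,
\[
\|\omega_i(t)-\omega_i^\infty\|_{H^{-2}}\lesssim\frac\eps t,\qquad
\|\nabla(\Psi_i(t)-\Psi_i^\infty)\|_{L^\infty(r\le2M)}\lesssim\frac\eps t+\frac1{L^2+t}.
\]

(iii) (modified scattering) If $T_*=\infty$, define $\mathsf v_i$ by $\mathsf v_i(\Psi_i^\infty(r))=r^{-1}\partial_r\Psi_i^\infty(r)$. There are $f_i^\infty\in C^{n_0}(\T\times\R_+)$ such that, on $\cA_1$,
\begin{equation}\label{scat}
\big|\omega_i(t,x)-f_i^\infty\big(\vartheta-t\,\mathsf v_i(\Psi_i(t,x)),\,r\big)\big|\lesssim\eps/t .
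\end{equation}
\end{theorem}

\begin{remark}
The proof gives $\Psi_i-\Psi_i^\infty=\varphi+O(t^{-2})$ on $\cA_1$, where $\varphi$ is defined in \eqref{resp}. In Theorem \ref{T1}, $\varphi$ has size exactly $1/t$ whenever $\sum_{j\neq i}\gamma_j(z_i^\infty-z_j^\infty)^{-2}\ne0$. The phase in \eqref{scat} then differs at order one from the radial phase $\vartheta-t\,\mathsf v_i(\Psi_i^\infty)$ that describes a single vortex.
\end{remark}

\begin{remark}
The Gevrey order $11/10$ is a convenient choice, and we do not reach the order $2$ of \cite{IJ1}. The limits are shown to have any prescribed finite smoothness, rather than Gevrey smoothness. As in \cite{IJ1}, the clouds vanish near the vortices.
\end{remark}

\subsection{Main ideas of the proof}

\subsubsection{Renormalization}
We start from the scheme of \cite{IJ1}, which builds on \cite{BM}. One recenters at the vortex and uses as a coordinate an angular velocity $v$ determined by time averages of the solution. One then propagates Gevrey regularity with a time-dependent imbalanced weight, commuted through an elliptic operator with variable coefficients.

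The new obstacle is the strain. Since $\Theta\sim1/t$ and $\nabla\omega\sim\eps t$, the term $\{\Theta,\omega\}$ is as large as $\omega$ for all time. We remove it by replacing circles with the level sets of an adiabatic invariant of the strained flow. The strain deforms the cloud, and the field of the deformed cloud must be included in this flow. Such self-consistent deformations appear in the viscous theory of Gallay \cite{Ga}. Solution-dependent action-angle variables were used in kinetic theory by Chaturvedi and Luk \cite{CL}.

\subsubsection{A space-time vector field}
The new coordinates are not rotation invariant, so the Green function couples angular modes. The usual field $\partial_v+t\partial_\theta$ (see \cite{WZZ}) then has commutators with the Laplacian that are not small. We use instead
\[
S=t\partial_t-v\partial_v .
\]
It annihilates the phase $tv$, and its commutator with the Laplacian has bounded coefficients. It also acts boundedly on the factor $t^{1/2+\ii\varsigma}$ in \eqref{spiral}.

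\subsubsection{The weights}
We control derivatives of order $n$ in $L^2$. The angular mean receives the extra weight $t^2$ in $H^{-2}$. For $n\gtrsim t^{9/10}$, where echoes can occur, the other modes receive a weight of size about $t^{3/2}$ in $H^{-2}$. This coarse imbalanced weight suffices because the nonlinearity has the form $\curl\dv(u\otimes u)$. It contains an arctangent factor, as in \cite{Al,Zi}. We let the Gevrey radius decay like a small power of $t$, and recover bounded low derivatives separately by a normal form.

\subsection{Organization}
Section \ref{S2} introduces the coordinates and the bootstrap proposition, from which Section \ref{S3} derives the theorems. Section \ref{S4} contains the product rules and the bounds on $G$ and $\Theta$. Sections \ref{S5} and \ref{S6} improve the finite-order bounds and the Gevrey energy.

\section{Adapted coordinates, the energy functional, and the main proposition}\label{S2}

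\subsection{Parameters and slow functions}
Set $\sigma=11/10$, $\eta=10^{-3}$, $\eps_1=\eps^{2/3}$, $s=\log t$, $T_m=2^m$, and
\[
\lambda=(L^2+t)^{-1/2},\qquad\varrho=(\eps_1^{-1}+t)^{-1}.
\]
Then $\lambda\le\eps$, $\lambda^2\le\varrho\le\min(\eps_1,1/t)$, $\eps_1/t\le2\varrho$, and $\eps_1\varrho\le\eps t^{-1/2}$. We choose a large integer $\ell$, then a large number $R$, and finally $\eps_0$. Implicit constants may depend on $N,M,c_0,\ell,R$, but not on $\eps$, $L$, the time interval, or the truncation order $N_*$ below. We always write $n=|\alpha|$. Let
\[
\nu_0(n)=\eta(n-3\ell)_+,\qquad \nu(n)=\nu_0(n)+\eta(n-6\ell)_+ .
\]
By convexity, for $q\le2\ell$,
\begin{equation}\label{super}
\nu(i+q)+\nu(j+q)\le\nu(i+j+q),\qquad \nu(i)+\nu(j)\le\nu(i+j)-\eta\ell\ \ \text{ if }i,j\ge2\ell .
\end{equation}
The first inequality also holds for $\nu_0$. We shall often use
\begin{equation}\label{binom}
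\sum_{|\beta|=j}\binom\alpha\beta=\binom nj,\qquad \sum_{j=0}^n\binom nj^{1-\sigma}\lesssim1 .
\end{equation}

A function is \emph{slow}, $w\in\cS_q(A)$, if all its derivatives in $(s,x)$ satisfy
\[
|\partial^\alpha_{s,x} w|\le A\,C^{n+1}t^{\nu_0(n+q)}(n!)^\sigma ,
\]
with $C$ independent of $R$. We write $\cS(A)$ if $q\le-50$. A derivative raises $q$ by one, and
\begin{equation}\label{trade}
\cS_q(A)\subseteq\cS_{-100}(At^{1/4})\qquad(q\le100).
\end{equation}
Gevrey classes are closed under products, compositions and inversion of nondegenerate maps, with constants depending only on the given bounds \cite{Ya}. The same is true of slow functions. Indeed, by \eqref{super}, the powers of $t$ in each term of the Leibniz or Fa\`a di Bruno formula multiply to at most $t^{\nu_0(n+q)}$, and the remaining sum is the classical one.

We usually omit the index $i$, and norms are summed over $i$. Let $\psi_0=\frac\kappa{2\pi}\log r$, and let $I_q$ be the image of $\cA_q$ under $r\mapsto\kappa/(2\pi r^2)$. We fix Gevrey-$\sigma$ cutoffs with values in $[0,1]$:
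\begin{itemize}
\item $\chi_\circ(v)=1$ on $I_2$, supported in $I_3$, and $\chi(v)=1$ on $I_4$, supported in $I_5$;
\item $\chi_\sharp(r)=1$ on $\cA_2$, supported in $\cA_3$, and $\chi_\flat(r)=1$ on $\cA_7$, supported in $\cA_8$;
\item $\chi_0$ is nondecreasing, vanishes on $[0,1/2]$, and equals $1$ on $[1,\infty)$;
\item $\chi_1$ vanishes near $1$ and equals $1$ near $2$.
\end{itemize}
We also fix $\chi_2\in C_c^\infty(1/2,1)$ with $\int\chi_2\,dt/t=1$.

\subsection{The background flow}
Let $d_i=\gamma_i^{-1}\int x\,\omega_i\,dx$, $X_i=P_i+d_i$, and $\kk_{ij}(t;x,y)=(P_i-P_j+x-y)^{-1}$. The self-interaction of $\mu_i$ does not move its center $X_i$, so
\begin{equation}\label{center}
\dot X_i=\frac{\ii}{2\pi\gamma_i}\sum_{j\ne i}\overline{\iint\kk_{ij}\,d\mu_id\mu_j},\qquad
\iint\kk_{ij}\,d\mu_id\mu_j=\frac{\gamma_i\gamma_j}{Z}+\frac1{Z^2}\iint y'^2\,\kk_{ij}\,d\mu_id\mu_j .
\end{equation}
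Here $Z=X_i-X_j$ and $y'=x-d_i-y+d_j$, which has integral zero. Thus, while the supports are bounded and \eqref{D} holds, $X$ solves \eqref{PV} up to an error $O(\eps\lambda^3)$.

Let $X^m$ solve \eqref{PV} with $X^m(T_m)=X(T_m)$. The Lipschitz constant of \eqref{PV} is $O(\lambda^2)=O(1/t)$, so Gronwall's inequality gives
\begin{equation}\label{shadow}
|X-X^m|\lesssim\eps t\lambda^3\le\eps\lambda\qquad\text{ on }[T_m,T_{m+2}].
\end{equation}
Set $\Theta_i^m=\frac1{2\pi}\sum_{j\ne i}\gamma_j\operatorname{Re}g(x,X_i^m-X_j^m)$ and $\Theta^{-1}=\Theta^0$.

The radial part of the background is defined recursively. Let $F_0=\omega_0=0$ and $h_{-1}=h_0=\psi_0$; from now on a subscript $m$ on $\omega$ is the dyadic index. Suppose that the coordinates $(\theta,v)$ are known up to time $T_m$, $m\ge1$. Let $f(t,\theta,v)$ be the vorticity in these coordinates and $\av f$ its average in $\theta$. Put
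\begin{equation}\label{rec}
\begin{gathered}
F_m=\mathsf A_m\av f:=\int\av f\,\chi_2(t/T_m)\frac{dt}t,\qquad \omega_m(r)=F_m(\Omega_{m-1}(r)),\\
\Phi_m=\chi_\flat G\omega_m,\qquad h_m=\psi_0+\Pi_m\Phi_m,\qquad \Omega_m=\partial_rh_m/r .
\end{gathered}
\end{equation}
Here $\Pi_m$ is a radial Fourier cutoff on $\R^2$ whose symbol equals $1$ for $|\xi|\le T_m^\eta$ and vanishes for $|\xi|\ge2T_m^\eta$. For $t\in[T_m,T_{m+1}]$ and $\chi_1=\chi_1(t/T_m)$ define
\[
(h,\bar\Theta)=(1-\chi_1)(h_{m-1},\Theta^{m-1})+\chi_1(h_m,\Theta^m),\qquad \Omega=h_r/r .
\]
The background stream function is $\bar\Psi=h+\varphi$, where
\begin{equation}\label{resp}
\varphi=\bar\Theta+G(a\varphi),\qquad a=\chi_\sharp\,\partial_r\Delta h/h_r .
\end{equation}
The term $a\varphi$ is the deformation of the cloud by the strain. Since $G$ commutes with rotations, $\varphi$ has zero mean in $\vartheta$.

\subsection{The change of variables}
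On $\cA_6$ we define $\tilde r,v,\theta$ by
\begin{equation}\label{coord}
h(t,\tilde r)=\bar\Psi-\frac{\partial_\vartheta^{-1}\varphi_t}{\Omega},\qquad v=\Omega(t,\tilde r),\qquad
\theta=\vartheta+\frac1\Omega\partial_\vartheta^{-1}\Big(\frac{\Omega_r\varphi}{h_r}-\frac{\varphi_r}r\Big).
\end{equation}
Write $z=(\theta,v)$, $x=K(t,z)$, $\nabla=\nabla_z$, and $J=\{v,\theta\}$. Euclidean operators now carry a subscript $x$, and $\partial_*$ is the time derivative at fixed $x$. Define $b$ and $b_*$ by
\[
\partial_*+\{\bar\Psi,\cdot\}=\partial_t+v\partial_\theta+b\cdot\nabla,\qquad \partial_*=\partial_t+b_*\cdot\nabla .
\]
The construction is controlled by the hypothesis
\begin{equation}\label{B1}
\|h_m-h_{m-1}\|_{H^n(\R^2)}\le\eps_1T_m^{-2+\nu_0(n+10)},\qquad n\le3\ell .
\end{equation}

\begin{lemma}\label{Lcoord}
Assume \eqref{D}, \eqref{B1}, and that the supports lie in $\cA_2$. Then $K(t)$ is a diffeomorphism, $K\in\cS(1)$, $h-\psi_0\in\cS(\eps_1)$, $\varphi\in\cS(\lambda^2)$, and $\Omega_m-\Omega_{m-1}\in\cS_{12}(\eps_1t^{-2})$ for $t\approx T_m$. Moreover, with $\bar f=\Delta_x\bar\Psi$ and some $J_0(t,v)\in\cS(1)$,
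\begin{gather*}
\theta-\vartheta,\ J-J_0\in\cS(\varrho),\qquad \tilde r-r-\varphi/h_r,\ b,\ b_*\in\cS(\varrho/t),\\
b^v-\Omega_t(t,\tilde r)\in\cS(\varrho t^{-2}),\qquad \bar f\in\cS(\eps_1),\qquad \partial_\theta\bar f,\ \partial_*\bar f\in\cS(\eps_1/t).
\end{gather*}
In particular $b^v\in\cS_{12}(\varrho t^{-2})$.
\end{lemma}

\begin{proof}
By frequency localization, \eqref{B1} holds for all $n$ with an extra factor $3^n$. The one-dimensional Sobolev inequality gives $h_m-h_{m-1}\in\cS_{11}(\eps_1t^{-2})$ for $t\approx T_m$. Hence $h_t\in\cS_{11}(\eps_1t^{-3})$ and $\Omega_t\in\cS_{12}(\eps_1t^{-3})$. Summing in $m$ with \eqref{trade} gives $h-\psi_0\in\cS_{-100}(\eps_1)$, so $a\in\cS(\eps_1)$.

By \eqref{D} and \eqref{shadow}, the points $X_i^m$ are at distances $\gtrsim1/\lambda$ and move with speed $O(t\lambda)=O(1/\lambda)$ in the variable $s$. They are therefore analytic in $s$ with a uniform radius, and $\bar\Theta\in\cS(\lambda^2)$. Equation \eqref{resp} is solved by a Neumann series in $L^\infty(\cA_6)$. Derivatives commute with the logarithmic part of $G$, and the other part is linear in $x$. Induction on the order, using \eqref{super}, \eqref{binom} and the smallness of $a$, gives $\varphi\in\cS(\lambda^2)$.

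The statements on $K$, $\theta-\vartheta$, $\tilde r$, $b_*$ now follow from \eqref{coord} and Taylor's formula. We take $J_0=(\Omega_r/r)(t,\tilde r)$, noting that $\tilde r$ depends only on $(t,v)$. The bounds on $\bar f=\Delta_xh+a\varphi$ follow because $\partial_\theta r\in\cS(\varrho)$.

Let $\bar D=\partial_*+\{\bar\Psi,\cdot\}=\partial_*+\Omega\partial_\vartheta+\{\varphi,\cdot\}$. Since $\bar D\bar\Psi=h_t+\varphi_t$,
\[
\bar D\big[h(t,\tilde r)\big]=h_t(t,r)-(\partial_*+\{\varphi,\cdot\})\big(\Omega^{-1}\partial_\vartheta^{-1}\varphi_t\big)=h_t(t,\tilde r)+\cS(\varrho t^{-2}).
\]
Thus $\bar D\tilde r\in\cS(\varrho t^{-2})$, which gives the formula for $b^v=\bar Dv$. Finally,
\[
\bar D\theta=\Omega+\Omega_r\varphi/h_r+\cS(\varrho/t)=v+\cS(\varrho/t).\qedhere
\]
\end{proof}

\subsection{The equations}
Let $\psi=\chi\cdot(\Psi-\bar\Psi)\circ K$ and $\cD=\partial_t+v\partial_\theta$. If $f$ is supported in $\T\times I_1$, then
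\begin{gather}
\cD f=-\cR,\qquad \cR=b\cdot\nabla f+\cN,\qquad \cN=\{\psi,f\}=J(\psi_vf_\theta-\psi_\theta f_v),\label{eqf}\\
\psi=\cG f+\chi\Theta+e,\qquad \cG f=\chi\cdot\big(G((\chi f)\circ K^{-1})\big)\circ K,\qquad e=\chi(\psi_0-\bar\Psi)\in\cS(\eps_1).\label{eqpsi}
\end{gather}
On $\T\times I_4$ we have $f=\Delta_x\psi+\bar f$. Therefore
\begin{equation}\label{divform}
\cN=\chi_\circ\{\psi,\Delta_x\psi\}+\chi_\circ\{\psi,\bar f\},\qquad \{\psi,\Delta_x\psi\}=\curl_x\dv_x(\nabla_x^\perp\psi\otimes\nabla_x^\perp\psi).
\end{equation}
Slow functions, and $\partial_*\psi$, are multiplied by cutoffs in $v$ when necessary; for $\partial_*\psi$ the cutoff equals $1$ on $I_3$ and is supported in $I_4$.

The mean $\av f$ needs a quadratic correction. Put
\[
E=\psi\Delta_x\psi+\tfrac12|\nabla_x\psi|^2=\dv_x(\psi\nabla_x\psi)-\tfrac12|\nabla_x\psi|^2,\qquad
\cL w=\chi_\circ J_0\,\partial_v\big(v^{-1}\av w\big),
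\]
and $U=\av f-\cL E$. We have $\partial_*E=\psi\Delta_x\partial_*\psi+\dv_x(\partial_*\psi\,\nabla_x\psi)$. Multiplying \eqref{eqf} by $\psi$ thus gives $v\psi f_\theta=-\partial_*E-E'$, where
\[
E'=\dv_x\big(f\psi\nabla_x^\perp\psi-\partial_*\psi\,\nabla_x\psi\big)+\psi\,\partial_*\bar f+\psi\,(b-b_*)\cdot\nabla f .
\]
Since $\av{\cN/J}=\partial_v\av{\psi f_\theta}$, we obtain
\begin{equation}\label{eqU}
\partial_tU=\cU:=-\av{b\cdot\nabla f}-\av{(1-J_0/J)\cN}-(\partial_t\cL)E+\cL\big(b_*\cdot\nabla E+E'\big).
\end{equation}

We use the commuting vector fields
\[
\Gamma=(\Gamma_1,\Gamma_2,\Gamma_3)=(S,\ \partial_\theta,\ \delta t^{-1}\partial_v),\qquad \delta=10^{-5}.
\]
From $t\cD=S+tv(\Gamma_2+\delta^{-1}\Gamma_3)$, $S(tv)=0$ and $\Gamma_3(tv)=\delta$ we get
\begin{equation}\label{comm}
t\cD\,\Gamma^\alpha w=\Gamma^\alpha(t\cD w)-\alpha_3\Gamma^\alpha w-\delta\alpha_3\Gamma^{\alpha-e_3+e_2}w .
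\end{equation}

\subsection{The energy functional and the bootstrap proposition}
Let $\zeta=(k,\xi)$ be the frequency on $\T\times\R$, let $\bar n=\max(n,8\ell)$, and define
\[
W_n=R^{\bar n}(\bar n!)^\sigma t^{\nu(\bar n)-10},\qquad
\cM=\mathbf 1_{k\ne0}\,\frac{t^{3/2}e^{\arctan(\xi/k)}}{\xi^2+t^{1/4}k^2},\qquad \chi_{0,n}=\chi_0(nt^{-9/10}).
\]
For an integer $N_*$ we set
\begin{gather*}
\cE_\alpha=\|\Gamma^\alpha f\|_{L^2}^2+t^4\|\Gamma^\alpha U\|_{H^{-2}}^2+\chi_{0,n}\|\cM\Gamma^\alpha f\|_{L^2}^2,\\
\cE=\sum_{n\le N_*}W_n^{-2}\cE_\alpha,\qquad \cF=\sum_{n\le N_*}\bar n\,W_n^{-2}\cE_\alpha .
\end{gather*}

\begin{proposition}\label{Main}
Let $N_*\ge T^2+20\ell$. Assume \eqref{B1} for $T_m<T$. On $[1,T]$ assume \eqref{D}, $\supp f\subseteq\T\times I_1$, and
\begin{align}
\|\Gamma^\alpha f\|_{L^2}\le\eps_1t^{\nu(n)},\qquad \|\Gamma^\alpha\psi\|_{L^2}&\le\eps_1t^{-2+\nu(n+10)}&&(n\le8\ell),\label{B2}\\
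\|\Gamma^\alpha f\|_{L^\infty}+t^2\|\Gamma^\alpha\psi\|_{L^\infty}&\le\eps_1&&(n\le2\ell+10),\label{B3}\\
\cE&\le\eps_1^2 .\label{B4}
\end{align}

(i) Then \eqref{B1}, for all $T_m\le T$, and \eqref{B2}--\eqref{B4} hold with $C\eps$ in place of $\eps_1$. The support of $f$ lies within $C\eps_1$ of $\T\times I_0$.

(ii) In addition, for $t\in[T_m,T_{m+1}]\cap[1,T]$ and $\tilde f=f+tJ\psi f_\theta/v$,
\[
t\|\omega(t)-\omega_m\|_{H^{-2}}+t^2\|\omega_m-\omega_{m-1}\|_{H^{2\ell}}+t^2\|(1-\Pi_m)\Phi_m\|_{H^{2\ell}}+t^2\|\cD\tilde f\|_{L^\infty}\lesssim\eps ,
\]
where $\omega_{-1}=0$.
\end{proposition}

\section{Proofs of the main theorems}\label{S3}

\subsection{The initial time}
The functions $\omega_i,\kk_{ij}$ solve \eqref{Eul} and $\partial_t\kk_{ij}=-\kk_{ij}^2(\dot P_i-\dot P_j)$. On the supports, $\nabla_x\Psi$ and $\dot P$ are polynomial in $(\omega,\kk)$ and lose no derivative. We induct on the number $p$ of time derivatives, using the consequence
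\[
\sum_j\binom nj(j!)^\sigma((n-j+1)!)^\sigma\lesssim((n+1)!)^\sigma
\]
of \eqref{binom}. With $1\ll A_1\ll A_2$ this gives, at $t=1$,
\[
|\partial_t^p\partial_x^\alpha\omega|\le C\eps A_2^pA_1^{n}((p+n)!)^\sigma,\qquad |\partial_t^p\kk|\le C\eps A_2^p(p!)^\sigma .
\]
Near $t=1$ we have $\bar\Psi=\psi_0+\Theta^0$, so $K$ is analytic. Consequently
\begin{equation}\label{init}
\|\Gamma^\alpha f(1)\|_{H^2}+\|\Gamma^\alpha\psi(1)\|_{H^2}+\|\Gamma^\alpha U(1)\|_{H^2}\le\eps\,C^{n+1}(n!)^\sigma ,
\end{equation}
with $C$ independent of $R$. For large $R$, \eqref{B2}--\eqref{B4} hold at $t=1$ with $C\eps$ in place of $\eps_1$.

\subsection{Proof of Theorem \ref{T2}}
Fix $T<T_*$ and $N_*\ge T^2+20\ell$. The quantities in Proposition \ref{Main} involve finitely many derivatives of a smooth solution, so they are continuous in time. The improved bound \eqref{B1} at time $T_m$ allows us to continue the coordinates past $T_m$. By a continuity argument, the conclusions of the proposition hold on $[1,T]$. This proves (i).

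Let $T_*=\infty$. Then $\omega_m$ converges in $H^{2\ell}$ to a radial function $\omega^\infty$, and $h(t)$ converges in $H^{2\ell}(\cA_6)$ to $\Psi^\infty$, both with error $O(\eps t^{-2})$. This gives the first bound in (ii). On $\T\times I_4$,
\[
\Psi-\Psi^\infty=\psi+\varphi+(h-\Psi^\infty),
\]
and $|\nabla\psi|\lesssim\eps/t$. Away from the supports the kernel of $G$ is smooth and $\nabla_x\Theta=O(\lambda^2)$. The second bound in (ii) follows.

The function $\tilde f(t,\theta+tv,v)$ has time derivative $O(\eps t^{-2})$, so it converges uniformly to some $f^\infty(\theta,v)$ with error $O(\eps/t)$. The substitution $\theta\mapsto\theta+tv$ commutes with $S$ and $\partial_\theta$. Passing to the limit in \eqref{B3}, in the sense of distributions, we get $|(v\partial_v)^p\partial_\theta^qf^\infty|\lesssim\eps$ for $p+q\le2\ell$. Finally,
\[
f-\tilde f=O(\eps/t),\qquad \theta-\vartheta=O(1/t),\qquad v=\mathsf v(\Psi^\infty(r))+O(1/t),
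\]
and $v=\mathsf v(\Psi)+O(t^{-2})$ by \eqref{coord}. This proves (iii), after relabeling the second variable of $f^\infty$. \qed

\subsection{Proof of Theorem \ref{T1}}
Let $Z=X_1-X_2$, and let $\mathsf z=(X_1-X_3)/Z$ be the shape of the triangle. The system \eqref{PV} conserves
\[
\mathsf H=\sum_{i<j}\gamma_i\gamma_j\log|X_i-X_j|^2\qquad\text{and}\qquad \mathsf I=\sum_{i<j}\gamma_i\gamma_j|X_i-X_j|^2 .
\]
Because $\sum_{i<j}\gamma_i\gamma_j=0$,
\[
\mathsf H=\gamma_1\gamma_3\log|\mathsf z|^2+\gamma_2\gamma_3\log|\mathsf z-1|^2,\qquad
\mathsf I/|Z|^2=\gamma_1\gamma_2+\gamma_1\gamma_3|\mathsf z|^2+\gamma_2\gamma_3|\mathsf z-1|^2 .
\]
For \eqref{PV} we also have $\dot Z/Z=\mathsf w(\mathsf z)/|Z|^2$ with $\mathsf w$ smooth, and
\[
2\operatorname{Re}\mathsf w=\frac{\gamma_3}\pi\operatorname{Im}\mathsf z\,\big(|\mathsf z-1|^{-2}-|\mathsf z|^{-2}\big).
\]
At the shape $\mathsf z^0$ of the given triple this quantity is positive. Hence $\operatorname{Im}\mathsf z^0\ne0$ and $|\mathsf z^0|\ne|\mathsf z^0-1|$. It follows that $\mathsf z\mapsto(\mathsf H,\mathsf I/|Z|^2)$ is a diffeomorphism near $\mathsf z^0$, uniformly for $\gamma$ near $\kappa^0$.

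Fix a small $c_1>0$, and suppose that $|\mathsf z-\mathsf z^0|\le c_1$ and $c_1\le\lambda^2|Z|^2\le1/c_1$ on some interval $[1,T]$. Then \eqref{D} holds for a suitable $c_0$, and Theorem \ref{T2}(i) applies. By \eqref{center},
\[
\dot{\mathsf H}=O(\eps\lambda^4),\qquad\dot{\mathsf I}=O(\eps\lambda^2),\qquad \tfrac d{dt}|Z|^2=2\operatorname{Re}\mathsf w+O(\eps\lambda^2).
\]
Since $\mathsf I(1)=O(\eps L^2)$, we get $\mathsf H-\mathsf H(1)=O(\eps)$ and $\mathsf I/|Z|^2=O(\eps)$. Thus $|\mathsf z-\mathsf z^0|\lesssim\eps$, and $|Z|^2\approx L^2+t$ with constants independent of $c_1$. Both assumptions improve, so the solution is global and \eqref{D} holds for all time.

Now let constants depend on $L$. We have $\mathsf H=\mathsf H_\infty+O(1/t)$ and $\mathsf I/|Z|^2=O(t^{-1}\log t)$. Hence $\mathsf z=\mathsf z_\infty+O(t^{-1}\log t)$, where $\mathsf z_\infty$ is the shape of an expanding triple. With $\mathsf w_\infty=\mathsf w(\mathsf z_\infty)$,
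\[
|Z|^2=2t\operatorname{Re}\mathsf w_\infty+O(\log^2t),\qquad \frac{\dot Z}Z=\frac{\mathsf w_\infty}{2t\operatorname{Re}\mathsf w_\infty}+O(t^{-2}\log^2t).
\]
The sum $\sum\gamma_iX_i$ is conserved and $(\sum\gamma_i)^2=\sum\gamma_i^2\ne0$. Also $d_i=O(1/t)$ by Theorem \ref{T2}(ii). Integration gives \eqref{spiral}. \qed

\section{Bounds on products, the Green operator, and the interaction}\label{S4}

From now on the hypotheses of Proposition \ref{Main} are in force.

\subsection{Coefficients}
Let $\cM_0=t^{3/2}/(\xi^2+t^{1/4}\av k^2)$. The weights $\mathsf m=\av\zeta^l$ and $\mathsf m=\cM_0\av\zeta^l$, $|l|\le8$, satisfy $\mathsf m(\zeta)\lesssim\av{\zeta-\zeta'}^{10}\mathsf m(\zeta')$ uniformly in $t$. We call a family of operators $\mathsf L(t)$ a \emph{coefficient of order $d$ and size $A$} if, for all these weights,
\begin{equation}\label{coef}
\big\|\mathsf m(D)\,(\ad_\Gamma^\beta\mathsf L)\,w\big\|_{L^2}\le A\,C^{|\beta|+1}t^{\nu_0(|\beta|)}(|\beta|!)^\sigma\big\|\mathsf m(D)\av D^dw\big\|_{L^2}.
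\end{equation}
Here $\ad_\Gamma^\beta$ is the iterated commutator, so that
\[
\Gamma^\alpha\mathsf Lw=\sum_\beta\binom\alpha\beta(\ad^\beta_\Gamma\mathsf L)\,\Gamma^{\alpha-\beta}w .
\]
Multiplication by a function in $\cS(A)$ is a coefficient, by Schur's test. So are $\partial_v$, $\partial_\theta$, $\av\cdot$, powers of $t$, integral operators with slow kernels, and compositions of coefficients.

\begin{lemma}\label{LG}
The operators $\cG$ and $[\partial_\theta,\cG]$ are coefficients of order $-2$ and size $O(1)$. Moreover, for $|\beta|\le3\ell$,
\begin{equation}\label{wiener}
\|(\ad^\beta_\Gamma\cG)w\|_{L^\infty}\lesssim\|\av\zeta^{-2}\widehat w\|_{L^1}.
\end{equation}
\end{lemma}

\begin{proof}
Write the kernel of $\cG$ as a function of $z$ and $y=z-z'$. Near $y=0$ we have $K(z)-K(z-y)=\mathsf Qy$, where $\mathsf Q(t,z,y)$ is a slow invertible matrix. The kernel is therefore a slow function times $\log|\mathsf Qy|$, plus a slow function. The fields $\Gamma$ generate the maps
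\[
(t,\theta,v)\mapsto\big(e^{p_1}t,\ \theta+p_2,\ e^{-p_1}(v+\delta p_3/t)\big).
\]
They act linearly on $y$, so conjugation by them preserves this form of the kernel. The kernel $\mathsf g_\beta$ of $\ad_\Gamma^\beta\cG$ is the derivative $\partial_p^\beta$ at $p=0$ of the conjugated kernel.

Derivatives of $\log|\mathsf Qy|$ with respect to $\mathsf Q$ are homogeneous of degree zero in $y$ and obey analytic bounds. Let $B_\beta=C^{|\beta|+1}t^{\nu_0(|\beta|)}(|\beta|!)^\sigma$. For $|\alpha|\le21$ and $1\le|\alpha'|\le3$ we get
\[
|\partial_z^\alpha\mathsf g_\beta|\lesssim B_\beta(1+|\log|y||),\qquad|\partial_z^\alpha\partial_y^{\alpha'}\mathsf g_\beta|\lesssim B_\beta|y|^{-|\alpha'|}.
\]
Such a function has Fourier transform in $y$ of size $O(\av{\zeta'}^{-2})$. To see this, integrate by parts once, split at $|y|=1/|\zeta'|$, and integrate by parts twice more in the outer region. The Fourier kernel of $\ad_\Gamma^\beta\cG$ is thus bounded by $B_\beta\av{\zeta-\zeta'}^{-21}\av{\zeta'}^{-2}$. Schur's test gives all the claims.
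\end{proof}

\subsection{Product rules}
Let $\widetilde W_n=R^n(n!)^\sigma t^{\nu(n)}$. By \eqref{B2} and \eqref{B4}, $\|\Gamma^\alpha f\|_{L^2}\le\eps_1\widetilde W_n$ for $n\le N_*$. We say that $w$ is \emph{tame of size $A$} if
\[
\|\Gamma^\alpha w\|_{L^2}\lesssim A\,t^{C_0}\widetilde W_{n+C_0}\qquad(n\le N_*-\ell),
\]
for an absolute constant $C_0\ll\ell$. Since $\partial_v=\delta^{-1}t\Gamma_3$, one may replace $L^2$ by $H^{10}$ after enlarging $C_0$. By \eqref{super} and \eqref{binom}, products of tame functions and their images under coefficients are tame. We perform only a bounded number of these operations.

Let $\varpi_n$ be one of the sequences $1$ or $\varpi^\pm_n=\bar n^{\pm1/2}$, possibly multiplied by $\mathbf 1_{n\le N'}$. Define
\[
\|w\|_{\varpi,l}^2=\sum_{n\le N_*}\varpi_n^2W_n^{-2}\|\Gamma^\alpha w\|_{H^l}^2,\qquad |w|_\infty=\max_{n\le2\ell}\|\Gamma^\alpha w\|_{L^\infty}.
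\]
A family $(r_\alpha)_{n\le N_*}$ is \emph{negligible of size $A$} if $\|r_\alpha\|_{H^4}\lesssim At^{-20}\bar n^{-20}W_n$.

\begin{lemma}\label{Lprod}
Let $w_1,w_2$ be tame of sizes $A_1,A_2$, and let $\mathsf L$ be a coefficient of order $d\le2$ and size $A$.

(i) In $\Gamma^\alpha(w_1w_2)$, the terms with more than $2\ell$ derivatives on each factor are negligible of size $A_1A_2$. In $\Gamma^\alpha\mathsf Lw_1$, the terms with $|\beta|>2\ell$ are negligible of size $AA_1$. If $w\in\cS(A)$, then $(\Gamma^\alpha w)$ is negligible of size $A$.

(ii) Uniformly in $N'$,
\begin{align*}
\|w_1w_2\|_{\varpi,0}&\lesssim|w_1|_\infty\|w_2\|_{\varpi,0}+|w_2|_\infty\|w_1\|_{\varpi,0}+A_1A_2t^{-20},\\
\|\mathsf Lw_1\|_{\varpi,l}&\lesssim A\|w_1\|_{\varpi,l+d}+AA_1t^{-20}.
\end{align*}
The last bound also holds with the weights $\cM_0\av\zeta^l$, $|l|\le1$, and remainder $AA_1t^{-18}$. All statements remain true if $\cS$ is replaced by $\cS_{100}$.
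\end{lemma}

\begin{proof}
For $2\ell<j<n-2\ell$, \eqref{super} gives
\[
\binom nj\widetilde W_{j+C_0}\widetilde W_{n-j+C_0}\lesssim n^{3C_0}\binom nj^{-1/10}t^{4\eta C_0-\eta\ell}\,\widetilde W_n .
\]
Here $\binom nj\gtrsim n^{2\ell}$ and $\widetilde W_n\lesssim t^{10}W_n$. For large $\ell$ the sum over $j$ is negligible. The same computation treats a coefficient when both orders exceed $2\ell$.

Suppose instead that at most $2\ell$ derivatives fall on $w_1$, or that there is no factor $w_1$. The term is then bounded by $AA_1t^{C_0}\bar n^{2\ell}C^n(n!)^\sigma t^{\nu_0(n+100)}$. This is negligible, because $R\ge4C$ and $\nu(\bar n)-\nu_0(\bar n)\ge2\eta\ell$.

In each remaining term one factor carries $j\le2\ell$ derivatives. Part (ii) follows from $\binom nj\varpi_n/W_n\lesssim\varpi_{n-j}/W_{n-j}$.
\end{proof}

\subsection{The interaction between the vortices}

\begin{lemma}\label{LT}
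We have $|S^n\kk|\lesssim\lambda\widetilde W_n$ and $\|\Gamma^\alpha(\chi\Theta)\|_{H^4}\lesssim\lambda\widetilde W_n$ for $n\le N_*$. Moreover,
\begin{align*}
\|\chi\Theta\|_{\varpi,4}&\lesssim\lambda\|f\|_{\varpi,-2}+\eps_1t^{-20},\\
\|\chi\partial_*\Theta\|_{\varpi,0}&\lesssim\|f\|_{\varpi,-2}+\|\partial_*f\|_{\varpi,-2}+\eps_1t^{-20}.
\end{align*}
\end{lemma}

\begin{proof}
We measure $\kk$ in the Banach algebra of bounded holomorphic functions on $\{|x|,|y|<2^{10}M\}$. Let $\mathfrak m(t)$ be the functional $\phi\mapsto\int\phi\,\omega\,dy$ on such functions of $y$. It is obtained from $f$ by integral operators with slow kernels. Thus
\[
|S^n\mathfrak m|\lesssim\eps_1\widetilde W_n,\qquad \|\mathfrak m\|_\varpi\lesssim\|f\|_{\varpi,-2}+\eps_1t^{-20},
\]
and the same bounds hold for $d_i$. For $n\ge1$,
\begin{equation}\label{krec}
S^n\kk_{ij}=-S^{n-1}\Big[\kk_{ij}^2\big(t\dot X_i-t\dot X_j-Sd_i+Sd_j\big)\Big].
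\end{equation}
By \eqref{center}, $\dot X$ is linear in $\overline\kk$ and at most quadratic in $\overline{\mathfrak m}$.

Suppose that $|S^p\kk|\le B\lambda\widetilde W_p$ for $p<n$, where $B$ is the constant given by \eqref{D} for $p=0$. Then \eqref{krec}, \eqref{super} and \eqref{binom} give
\[
|S^n\kk|\le CB^3t\lambda^3\widetilde W_{n-1}+C_RB^2\lambda^2\eps_1\widetilde W_n ,
\]
with $C$ independent of $R$. Since $t\lambda^2\le1$ and $\widetilde W_{n-1}\le\widetilde W_n/R$, the induction closes.

The proof of Lemma \ref{Lprod} applies to these Banach-valued functions of $t$. From \eqref{krec} we get
\[
\|\kk\|_\varpi\lesssim\Big(\sum_n\varpi_{n+1}^2W_{n+1}^{-2}|S^n\kk|^2\Big)^{1/2}+\lambda\|f\|_{\varpi,-2}+\eps_1t^{-20}.
\]
Since $W_n/W_{n+1}\le1/n$ for $n\ge8\ell$, the terms with $n$ above a large constant are absorbed on the left. The finitely many others are removed by using the same inequality with truncated $\varpi$, inductively in $N'$. Hence $\|\kk\|_\varpi\lesssim\lambda\|f\|_{\varpi,-2}+\eps_1t^{-20}$.

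Now $g(x,P_i-P_j-y)=\int_0^x[\kk_{ij}(x',y)-\kk_{ij}(0,y)]\,dx'$. So $\Theta$ is the real part of a holomorphic function of $x$ that is bilinear in $\kk$ and $\mu$. By Cauchy's formula, $\Theta\circ K$ is an integral of functions of $t$ multiplied by slow functions. This gives the bounds on $\Theta$. For $\partial_*\Theta$ we use in addition the formula for $\partial_t\kk$, and the fact that $\partial_t\mathfrak m$ and $\dot d$ are moments of $\partial_*f$.
\end{proof}

By \eqref{eqpsi} and these lemmas, $\psi$ is tame of size $\eps_1$, and
\begin{equation}\label{ell}
\|\psi\|_{\varpi,l+2}\lesssim\|f\|_{\varpi,l}+\eps_1t^{-20}\qquad(l=-2,-1,0).
\end{equation}
In particular, by \eqref{B4}, the bounds \eqref{B2} extend to $n\le10\ell$, up to a constant.

\section{Bootstrap estimates, I: derivatives of finite order}\label{S5}

We write $w\in\cO^l_q(A)$ if $\|\Gamma^\alpha w\|_{H^l}\lesssim At^{\nu(n+q)}$ for $n\le n_*$, and omit $l$ when it is zero. Initially $n_*=10\ell$. It decreases by a bounded amount at each step, and so stays above $9\ell$. The following rules come from \eqref{super}.
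\begin{itemize}
\item[(O1)] $\Gamma$ raises $q$ by one, and $\cO_q^l(A)\subseteq\cO_0^l(At^{1/4})$ for $q\le100$.
\item[(O2)] A coefficient of order $d$ and size $B$ maps $\cO_q^{l+d}(A)$ to $\cO^l_q(AB)$. If $|\partial_{s,z}^\alpha w|\lesssim Bt^{\nu(n+q-2)}$, multiplication by $w$ maps $\cO_q^l(A)$ to $\cO_q^l(AB)$ for $|l|\le2$.
\item[(O3)] If $w_p\in\cO_q(A_p)$ and $|w_p|_\infty\lesssim A_p$ for $p=1,2$, then $w_1w_2\in\cO_q(A_1A_2)$.
\item[(O4)] If $w$ is compactly supported and independent of $t$, then $\|\Gamma^\alpha w\|_{H^l}\lesssim\|w\|_{H^{n+l}}$.
\end{itemize}
In (O3), when both factors carry more than $2\ell$ derivatives, Sobolev embedding costs $t^2$ and \eqref{super} gains $t^{-\eta\ell}$. The sup norms needed below always come from \eqref{B3}.

We have $\psi\in\cO_{10}(\eps_1t^{-2})$, and $\psi\in\cO^2_{0}(\eps_1)$ by \eqref{eqpsi}. Interpolation and the identity $t\partial_t=S+v\partial_v$ give
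\begin{equation}\label{psi0}
\nabla\psi\in\cO_{10}(\eps_1/t),\qquad\partial_*\psi\in\cO_{10}(\eps_1t^{-2}),\qquad E\in\cO_{10}(\eps_1^2t^{-2}).
\end{equation}
In the bounds that lead back to $\psi$ the index $10$ must not increase. By (O1), a larger index is harmless whenever there is a spare factor $t^{-1/4}$.

\subsection{The vorticity}

\begin{lemma}\label{Lf}
We have $f\in\cO_0(\eps)$ and $\cR\in\cO_{20}(\eps_1^2/t)$.
\end{lemma}

\begin{proof}
Lemma \ref{Lcoord} gives $b\cdot\nabla f\in\cO_{14}(\eps_1\varrho/t)$, and (O3) gives $\cN\in\cO_{11}(\eps_1^2/t)$. Substituting $\partial_v=v^{-1}(t\cD-S)-t\partial_\theta$ in $\cN$ and using $\cD f=-\cR$, we find
\[
\cN=\frac Jv\Big[(t\cD\psi-S\psi)f_\theta+\psi_\theta(t\cR+Sf)\Big]=\frac{tJ}v(\cD\psi)f_\theta+\cO_{20}(\eps_1^2t^{-2}).
\]
The first term is removed by passing to $\tilde f$. Since $\cD(tJ/v)\in\cS(1)$,
\begin{equation}\label{nf}
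\cD\tilde f=-b\cdot\nabla f+\cD(tJ/v)\psi f_\theta-\frac{tJ}v\psi\,\cR_\theta+\cO_{20}(\eps_1^2t^{-2})\in\cO_{20}\big(\eps_1\varrho/t+\eps_1^2t^{-2}\big).
\end{equation}
Thus $t\cD\tilde f\in\cO_0(\eps t^{-1/4})$. By \eqref{comm},
\[
\partial_t\big(t^{\alpha_3}\|\Gamma^\alpha\tilde f\|_{L^2}\big)\lesssim t^{\alpha_3-1}\big(\alpha_3\|\Gamma^{\alpha-e_3+e_2}\tilde f\|_{L^2}+\eps t^{\nu(n)-1/4}\big).
\]
Induction on $\alpha_3$ and \eqref{init} give $\tilde f\in\cO_0(\eps)$. Finally, $\tilde f-f\in\cO_{11}(\eps_1^2/t)$.
\end{proof}

\begin{lemma}\label{Lne}
Let $f_{\ne}=f-\av f$. Then
\[
\cN,\cR\in\cO_{10}^{-2}(\eps t^{-2})\cap\cO_{20}^{-1}(\eps t^{-2}),\qquad f_\theta,f_{\ne}\in\cO^{-1}_1(\eps/t)\cap\cO_{10}^{-2}(\eps t^{-2}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{Lf}, $b\cdot\nabla f\in\cO_0^{-1}(\eps t^{-2})$. Also $\chi_\circ\{\psi,\bar f\}\in\cO_{10}^{-1}(\eps_1^2t^{-2})$. The bound for $\cN$ in $\cO^{-2}_{10}$ follows from \eqref{divform} and \eqref{psi0}. For the other bound write
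\[
J^{-1}\{\psi,\Delta_x\psi\}=\partial_\theta(\psi_v\Delta_x\psi)-\partial_v(\psi_\theta\Delta_x\psi).
\]
Here $\psi_\theta\Delta_x\psi\in\cO_{15}(\eps_1^2t^{-2})$. Since $\Delta_x\psi=|\nabla_xv|^2\psi_{vv}+\cO_{15}(\eps_1/t)$, we also have
\[
\psi_v\Delta_x\psi=\tfrac12\partial_v\big(|\nabla_xv|^2\psi_v^2\big)+\cO_{15}(\eps_1^2t^{-2}).
\]
This proves the claims on $\cN$ and $\cR$. Next, \eqref{eqf} can be written as
\begin{equation}\label{alg}
vf_\theta=-t^{-1}(Sf+v\partial_vf)-\cR .
\end{equation}
It gives $f_\theta\in\cO_1^{-1}(\eps/t)$, and the same for $f_{\ne}$. We then project \eqref{alg} on the nonzero modes and insert this bound on the right, which gives the last claim.
\end{proof}

\subsection{The mean}
Let $t\in[T_m,T_{m+1}]$ and $D_m=\Omega_m-\Omega_{m-1}$. We first note that
\begin{equation}\label{Dm}
\chi_\circ D_m(\tilde r)\in\cO_{10}^{-2}(\eps_1t^{-2}).
\end{equation}
Indeed, $\tilde r=\Omega(t,\cdot)^{-1}(v)$. Replacing it by $\Omega_{m-1}^{-1}(v)$ makes an error in $\cS_{15}(\eps_1t^{-4})\subseteq\cS(\eps_1t^{-3})$. The resulting function is independent of $t$ and lies in $\cS_{12}(\eps_1t^{-2})$, so (O4) applies.

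\begin{lemma}\label{Lmean}
For $t\in[T_m,T_{m+1}]$ we have $\av f-F_m\in\cO_{10}^{-2}(\eps t^{-2})\cap\cO_{11}^{-1}(\eps t^{-2})$. For $n\le9\ell$,
\[
\|F_m\|_{H^n}\lesssim\eps T_m^{\nu(n)},\qquad\|F_m-F_{m-1}\|_{H^n}\lesssim\eps T_m^{-2+\nu(n+12)} .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1.} We show that $\partial_sU=t\,\cU\in\cO_{10}^{-2}(\eps t^{-2})$, going through the terms of \eqref{eqU}.

The terms $tb^\theta f_\theta$ and $t(1-J_0/J)\cN$ are handled by Lemma \ref{Lne}. By Lemmas \ref{Lcoord} and \ref{Lf}, $t(b^v-\Omega_t)f_v\in\cO_0^{-1}(\eps t^{-2})$. In the term
\[
t\Omega_tf_v=\big(\partial_s\chi_1\big)D_m(\tilde r)\,\big(\bar f_v+\partial_v\Delta_x\psi\big)
\]
we use \eqref{Dm} for the first summand. For the second we use $\partial_v\Delta_x\psi\in\cO_{10}^{-2}(\eps_1/t)$ and $D_m\in\cS(\eps_1t^{-7/4})$.

The two terms containing $E$ are handled by \eqref{psi0}. Finally $E'\in\cO_{10}^{-1}(\eps_1^2t^{-3})$, by \eqref{psi0}, Lemma \ref{Lcoord}, and the identity $\psi\nabla f=\nabla(\psi f)-f\nabla\psi$.

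\textbf{Step 2.} Let $w(t,v)$ be supported in $I_3$. Since $v\partial_v=\partial_s-S$, integration by parts in $s$ gives
\begin{equation}\label{avg}
\|\mathsf A_mw\|_{H^{n+l}}\lesssim\sup_{t\in[T_{m-1},T_m]}\sum_{p\le n}\|S^pw\|_{H^l}.
\end{equation}
We also have $S^n\mathsf A_mw=\mathsf A_m(S-\partial_s)^nw$. In the expansion, $\mathsf A_mS^nw$ differs from $S^nw(t)$ by a time integral of $S^n\partial_sw$. Every other term contains $\partial_sw$, and any further $\partial_s$ can be moved onto $\chi_2$. Hence
\[
\|S^n(w-\mathsf A_mw)(t)\|_{H^{-2}}\lesssim\sup_{[T_{m-1},t]}\sum_{p\le n}\|S^p\partial_sw\|_{H^{-2}} .
\]
The identity $v\partial_v(w-\mathsf A_mw)=\partial_sw-S(w-\mathsf A_mw)$ controls the $\Gamma_3$ derivatives by induction. It also gains one Sobolev derivative at the cost of one $S$. By Step 1,
\[
U-\mathsf A_mU\in\cO_{10}^{-2}(\eps t^{-2})\cap\cO_{11}^{-1}(\eps t^{-2}).
\]
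Also $\cL E\in\cO_{10}^{-1}(\eps_1^2t^{-2})$, and the same holds for $\mathsf A_m\cL E$ by \eqref{avg} and (O4). This proves the first claim for $m\ge1$; for $m=0$ it follows from Lemma \ref{Lf}. The other claims follow from \eqref{avg} applied to $\av f$ and to $\av f-F_{m-1}$.
\end{proof}

\begin{lemma}\label{Lh}
For $n\le9\ell$ we have $\|\omega_m-\omega_{m-1}\|_{H^n}\lesssim\eps T_m^{-2+\nu(n+12)}$ and
\[
\|(1-\Pi_m)\Phi_m\|_{H^n}+\|h_m-h_{m-1}\|_{H^n}\lesssim\eps T_m^{-2+\nu(n+10)} .
\]
\end{lemma}

\begin{proof}
Write
\[
\omega_m-\omega_{m-1}=(F_m-F_{m-1})(\Omega_{m-1})+\big[F_{m-1}(\Omega_{m-1})-F_{m-1}(\Omega_{m-2})\big].
\]
The first bound follows from Lemma \ref{Lmean}, the bound $D_{m-1}\in\cS_{12}(\eps_1t^{-2})$, the chain rule and \eqref{super}. Since $G$ gains two derivatives, $\|\Phi_m-\Phi_{m-1}\|_{H^n}\lesssim\eps T_m^{-2+\nu(n+10)}$.

Let $n_1=3\ell+2990$, so that $\nu(n_1+10)=3$. For $n\ge n_1$, summation in $m$ gives $\|\Phi_m\|_{H^n}\lesssim\eps T_m^{-2+\nu(n+10)}$. For $n<n_1$,
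\[
\|(1-\Pi_m)\Phi_m\|_{H^n}\lesssim T_m^{-\eta(n_1-n)}\,\eps T_m=\eps T_m^{-2+\eta(n+10-3\ell)} .
\]
This bounds $(1-\Pi_m)\Phi_m$. The bound on $h_m-h_{m-1}$ follows from \eqref{rec}.
\end{proof}

Since $\nu=\nu_0$ on $[0,6\ell]$, this improves \eqref{B1}.

\subsection{The stream function}
For $t\in[T_m,T_{m+1}]$ let $w_m=F_m(v)-\omega_m(r)-a\varphi$. By \eqref{rec} and \eqref{resp},
\begin{equation}\label{dec}
\psi=\cG(f-F_m)+\cG w_m+\chi\big[(1-\Pi_m)\Phi_m+h_m-h\big]+\chi(\Theta-\bar\Theta).
\end{equation}

\begin{lemma}\label{Lpsi}
We have $\psi\in\cO_{10}(\eps t^{-2})$ and $\omega-\omega_m\in\cO_{10}^{-2}(\eps/t)$. The last three terms of \eqref{dec} have $\Gamma$-derivatives of order at most $2\ell+10$ bounded pointwise by $C\eps t^{-2}$.
\end{lemma}

\begin{proof}
The first term of \eqref{dec} is controlled by Lemmas \ref{Lne} and \ref{Lmean}. The third is controlled by Lemma \ref{Lh} and the chain rule. For the second, use $\omega_m(\tilde r)=F_m(v-\chi_1D_m(\tilde r))$ to write
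\begin{align*}
w_m={}&\chi_1D_m(\tilde r)\int_0^1F_m'\big(v-\tau\chi_1D_m(\tilde r)\big)\,d\tau\\
&+\Big[\omega_m(\tilde r)-\omega_m(r)-\omega_m'(r)\frac\varphi{h_r}\Big]+\chi_\sharp\,\partial_r(\omega_m-\Delta_xh)\frac\varphi{h_r}.
\end{align*}
The first summand is in $\cO_{10}^{-2}(\eps t^{-2})$ by \eqref{Dm} and (O2). The second is in $\cO_3(\eps t^{-2})$ by Taylor's formula and Lemma \ref{Lcoord}. In the third,
\[
\omega_m-\Delta_xh=\Delta_x\big[(1-\Pi_m)\Phi_m+h_m-h\big]
\]
has size $\eps t^{-2}$ with index at most $20$, and $\varphi$ supplies a spare factor $1/t$. Hence $w_m\in\cO_{10}^{-2}(\eps t^{-2})$. Keeping the term $\omega_m'\varphi/h_r$, we also get $\omega-\omega_m\in\cO^{-2}_{10}(\eps/t)$.

A radial function does not contribute to the moments $\int(\phi(y)-\phi(0))\,\omega\,dy$ with $\phi$ holomorphic. These moments, and in particular $d_i$, therefore have $n$-th $S$-derivatives of size $O(\eps t^{-1+\nu(n+10)})$. By Lemmas \ref{LT} and \ref{Lf}, the $n$-th $S$-derivative of the last term in \eqref{center} is $O(\eps\lambda^3t^{\nu(n)})$. Starting from \eqref{shadow} and differentiating the equations for $X$ and $X^p$, $p\in\{m-1,m\}$, we obtain inductively
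\[
|S^n(X-X^p)|\lesssim\eps\lambda t^{\nu(n)} .
\]
Since $\partial_Zg(x,Z)=O(|Z|^{-3})$, it follows that $\Theta-\Theta^p$ is the real part of a holomorphic function of $x$ whose $n$-th $S$-derivative is $O(\eps\lambda^3(\lambda+t^{-1})t^{\nu(n+10)})$. This controls the last term of \eqref{dec}.

Finally, the formulas above show that $w_m$ and the last two terms of \eqref{dec} have all $(s,z)$-derivatives of order at most $3\ell-40$ bounded by $C\eps t^{-2}$. This gives the pointwise statement.
\end{proof}

Lemmas \ref{Lf} and \ref{Lpsi} improve \eqref{B2}. It remains to improve \eqref{B3}.

\begin{lemma}\label{Linf}
For $n\le2\ell+10$ we have $\|\Gamma^\alpha f\|_{L^\infty}+t^2\|\Gamma^\alpha\psi\|_{L^\infty}\lesssim\eps$.
\end{lemma}

\begin{proof}
At the orders used here $\nu$ vanishes. Let $Y=\partial_v+t\partial_\theta=v^{-1}(t\cD-S)$. By \eqref{comm} and Lemmas \ref{Lf} and \ref{Lne}, for $n\le2\ell+11$,
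\[
\|Y\Gamma^\alpha f\|_{L^2}\lesssim\eps,\qquad\|Y\Gamma^\alpha f_{\ne}\|_{H^{-1}}\lesssim\eps/t .
\]
For $n\le2\ell+10$, the first bound gives $\|\widehat{\Gamma^\alpha f}\|_{L^1}\lesssim\|\av k\av{\xi+tk}\widehat{\Gamma^\alpha f}\|_{L^2}\lesssim\eps$. For $k\ne0$ we have
\[
\av\zeta^{-2}\lesssim t^{-2}+t^{-1}|\xi+tk|\av\zeta^{-2},
\]
and $\av k^{-1}\av\zeta^{-1}\in L^2$. Therefore $\|\av\zeta^{-2}\widehat{\Gamma^\alpha f_{\ne}}\|_{L^1}\lesssim\eps t^{-2}$. The same bound holds for $\av f-F_m$, by the $H^{-1}$ estimate in Lemma \ref{Lmean}. We conclude using \eqref{wiener}, \eqref{dec} and Lemma \ref{Lpsi}.
\end{proof}

Along characteristics $\dot v=b^v-J\psi_\theta=O(\eps_1t^{-2})$, which gives the support statement in Proposition \ref{Main}. Part (ii) of the proposition follows from Lemmas \ref{Lh} and \ref{Lpsi}, and from \eqref{nf} with the improved sup norms.

\section{Bootstrap estimates, II: the Gevrey energy}\label{S6}

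We now prove that $\cE\lesssim\eps^2$. We use Lemma \ref{Lprod} throughout, together with the following consequence of \eqref{B3}:
\[
t^2|\psi|_\infty+t^2|\psi_\theta|_\infty+t^2|\partial_*\psi|_\infty+t|\nabla\psi|_\infty+|\nabla^2\psi|_\infty+|f|_\infty\lesssim\eps_1 .
\]
Define
\[
Q_\varpi=\|f\|_{\varpi,0}+t^2\|f\|_{\varpi,-2}+t^2\|f_\theta\|_{\varpi,-2}+\eps_1t^{-10},\qquad \mathsf B=\cF^{1/2}+\eps_1t^{-5}.
\]
By interpolation, $t\|f\|_{\varpi,-1}\le(\|f\|_{\varpi,0}\,Q_\varpi)^{1/2}\le Q_\varpi$.

\subsection{Bounds on the field}

\begin{lemma}\label{LQ}
We have
\begin{gather}
t^2\|\psi\|_{\varpi,0}+t\|\psi\|_{\varpi,1}+\|\psi\|_{\varpi,2}+t^2\|\psi_\theta\|_{\varpi,0}+t^2\|\partial_*\psi\|_{\varpi,0}\lesssim Q_\varpi,\label{Q1}\\
t^2\|\cN\|_{\varpi,-2}+t^2\|\cR\|_{\varpi,-2}+t^2\|E\|_{\varpi,0}+t^3\|\cU\|_{\varpi,-2}\lesssim\eps_1Q_\varpi .\label{Q2}
\end{gather}
If $\varpi$ is truncated at $N'<N_*$, then
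\begin{equation}\label{Q3}
Q_\varpi\lesssim\|f\|_{\varpi,0}+t^2\|U\|_{\varpi,-2}+t\|Sf\|_{\varpi,-2}+\eps_1t^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
We drop $\varpi$ from the norms. The first four bounds in \eqref{Q1} follow from \eqref{ell} and Lemmas \ref{LG} and \ref{LT}. By \eqref{divform} and the product rule,
\[
t^2\|\cN\|_{-2}\lesssim\eps_1\big(t\|\psi\|_1+t^2\|\psi\|_0+\eps_1t^{-10}\big)\lesssim\eps_1Q .
\]
The terms $t^2b\cdot\nabla f$ and $t^2b_*\cdot\nabla f$ are $O(\varrho Q)$ in the same norm, and $t^2\|E\|_0\lesssim\eps_1Q$. Hence $\partial_*f=-vf_\theta-\cR+b_*\cdot\nabla f$ satisfies $t^2\|\partial_*f\|_{-2}\lesssim Q$. On $\T\times I_4$,
\[
\partial_*\psi=\cG\partial_*f+\partial_*\Theta+\partial_*e ,
\]
so Lemma \ref{LT} completes the proof of \eqref{Q1}.

In \eqref{eqU} we treat the two components of $b$ separately:
\[
t^3\|\av{b\cdot\nabla f}\|_{-2}\lesssim t^2\varrho\|f_\theta\|_{-2}+t\varrho\|f\|_{-1}+\eps_1^2t^{-10}\lesssim\eps_1Q .
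\]
The terms of $t^3\cU$ containing $\cN$ or $E$ are controlled by $t^2\|\cN\|_{-2}+t^2\|E\|_0$. Finally, using $\psi\nabla f=\nabla(\psi f)-f\nabla\psi$ and the product rule,
\[
t^3\|E'\|_{-1}\lesssim\eps_1\big(\|f\|_0+t^2\|\psi\|_0+t\|\psi\|_1+t^2\|\partial_*\psi\|_0+\eps_1t^{-10}\big).
\]
This proves \eqref{Q2}. By \eqref{alg} and the identity $\av f=U+\cL E$,
\begin{align*}
t^2\|f_\theta\|_{-2}&\lesssim t\|Sf\|_{-2}+(\|f\|_0\,Q)^{1/2}+\eps_1Q+\eps_1t^{-10},\\
t^2\|f\|_{-2}&\lesssim t^2\|f_\theta\|_{-2}+t^2\|U\|_{-2}+\eps_1Q .
\end{align*}
Absorbing $Q$ gives \eqref{Q3}.
\end{proof}

\begin{lemma}\label{Lrange}
We have
\begin{gather}
Q_{\varpi^+\mathbf 1_{n\le t^{9/10}}}\lesssim\mathsf B,\qquad Q_{\varpi^-}\lesssim\mathsf B,\label{R1}\\
\|f\|_{\varpi^+,-2}\lesssim t^{-5/4}\mathsf B,\qquad\|f\|_{\varpi^+,-1}\lesssim t^{-5/8}\mathsf B,\qquad\|\av f\|_{\varpi^+,-2}\lesssim t^{-13/8}\mathsf B .\label{R2}
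\end{gather}
\end{lemma}

\begin{proof}
Note that $W_{n+1}/W_n\lesssim\bar n^{\sigma}t^{2\eta}$. Let $Q_p$ correspond to $\varpi^+$ truncated at $t^{9/10}+p$, for $p\le250$. In this range $W_{n+1}/W_n\lesssim t^{0.992}$, so \eqref{Q3} gives
\[
Q_p\lesssim\mathsf B+t^{-0.008}Q_{p+1}.
\]
Since $Q_{250}\lesssim t^2\mathsf B$, iteration proves the first bound in \eqref{R1}.

For $n\ge t^{9/10}$ and $k\ne0$ we have $\chi_{0,n}=1$ and $\cM\gtrsim t^{5/4}\av\zeta^{-2}$. The divergence form of $E$ and \eqref{ell} give
\[
\|\av f\|_{\varpi^+,-2}\lesssim t^{-2}\mathsf B+\|E\|_{\varpi^+,-1}\lesssim t^{-2}\mathsf B+\eps_1t^{-1}\|f\|_{\varpi^+,-1}.
\]
Together with the bound just proved, this yields
\[
\|f\|_{\varpi^+,-2}\lesssim t^{-5/4}\mathsf B+\eps_1t^{-1}\big(\mathsf B\,\|f\|_{\varpi^+,-2}\big)^{1/2}.
\]
The three bounds in \eqref{R2} follow in turn.

For the second bound in \eqref{R1}, apply \eqref{Q3} to $\varpi=\varpi^-\mathbf 1_{n\le t^2}$. Then
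\[
t\|Sf\|_{\varpi,-2}\lesssim t^{1+2(\sigma-1)+2\eta}\|f\|_{\varpi^+,-2}\lesssim t^{1.202-1.25}\,\mathsf B .
\]
For $n>t^2$ it suffices to note that $\varpi^-_n\le t^{-2}\varpi_n^+$.
\end{proof}

\subsection{The energy increment}
We compute $t\partial_t\cE$ from \eqref{comm}, \eqref{eqf} and \eqref{eqU}. Let
\[
\cK=\sum_{n\le N_*}W_n^{-2}\chi_{0,n}\big\|\,|k|\,|\zeta|^{-1}\cM\,\widehat{\Gamma^\alpha f}\,\big\|_{L^2}^2 .
\]

\textbf{Step 1: linear terms.} Since $2(\nu(\bar n)-10)\ge\eta\bar n$, differentiating $W_n^{-2}$ contributes at most $-\eta\cF$. The derivative of $\chi_{0,n}$ and the term $-\alpha_3\Gamma^\alpha$ in \eqref{comm} have a favorable sign. The last term of \eqref{comm} preserves $n$ and contributes at most $2\delta\cF$. The factor $t^4$ contributes at most $\cF/(2\ell)$.

On the Fourier side $\cD=\partial_t-k\partial_\xi$, and
\[
t(\partial_t-k\partial_\xi)\log\cM\le\frac32+t^{7/8}-\frac{tk^2}{k^2+\xi^2}.
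\]
Where $\chi_{0,n}\ne0$ we have $t^{7/8}\le(2n)^{35/36}$. Thus $3+2t^{7/8}\le\eta\bar n/10$ there if $\ell$ is large. In total, the linear terms contribute at most $-\frac\eta2\cF-2t\cK$.

\textbf{Step 2: the $L^2$ norm.} Write $t\cR=V^2\Gamma_2f+V^3\Gamma_3f$, where
\[
V^2=t(b^\theta+J\psi_v),\qquad V^3=\delta^{-1}t^2(b^v-J\psi_\theta).
\]
Then $|V|_\infty\lesssim\eps_1$, and $\|V\|_{\varpi^-,0}\lesssim\mathsf B$ by \eqref{Q1} and \eqref{R1}. We expand $\Gamma^\alpha(t\cR)$, with $\Gamma^\beta$ falling on $V$, and pair it with $W_n^{-2}\Gamma^\alpha f$.

For $\beta=0$ we integrate by parts and use $|\Gamma_2V^2+\Gamma_3V^3|\lesssim\eps_1$. For $1\le j=|\beta|\le2\ell$ we use $\binom njW_{n-j+1}/W_n\lesssim\bar n$. These terms contribute $O(\eps_1\cF)$. The terms with $|\alpha-\beta|\le2\ell$ contribute $O(\eps_1\|V\|_{\varpi^-,0}\cF^{1/2})$, and the rest are negligible of size $\eps_1^2$. The total is $O(\eps_1\mathsf B^2)$.

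\textbf{Step 3: the mean.} By \eqref{Q2} and \eqref{R1}, the contribution of $\cU$ is at most
\[
Ct^4\|t\,\cU\|_{\varpi^-,-2}\|U\|_{\varpi^+,-2}\lesssim\eps_1\mathsf B^2 .
\]

\textbf{Step 4: the weight $\cM$.} Write
\[
\chi_\circ\{\psi,\bar f\}=\partial_\theta(a_1\psi)+\partial_v(a_2\psi)+a_3\psi ,
\]
where $a_1=-\chi_\circ J\bar f_v$, $a_2=\chi_\circ J\bar f_\theta$, and $a_3=\partial_\theta(\chi_\circ J)\bar f_v-\partial_v(\chi_\circ J)\bar f_\theta$. By Lemma \ref{Lcoord}, $a_1\in\cS(\eps_1)$ and $a_2,a_3\in\cS(\eps_1/t)$.

Let $\cR'=\cR-\partial_\theta(a_1\psi)$. By \eqref{divform}, \eqref{ell} and \eqref{R2},
\[
\|\cR'\|_{\varpi^+,-2}\lesssim\eps_1t^{-1}\big(\|f\|_{\varpi^+,-1}+\eps_1t^{-10}\big)\lesssim\eps_1t^{-13/8}\mathsf B .
\]
We have $\cM\lesssim t^{3/2}\av\zeta^{-2}$, and $1/\bar n\lesssim t^{-9/10}$ where $\chi_{0,n}\ne0$. So $\cR'$ contributes at most
\[
C\eps_1t^{5/2-13/8-9/10}\,\mathsf B^2\lesssim\eps_1\mathsf B^2 .
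\]

In the remaining term we move $\partial_\theta\av D^{-1}$ onto $\cM\Gamma^\alpha f$, which produces $\cK^{1/2}$. We then use $\cM\lesssim\cM_0$, \eqref{eqpsi}, and Lemmas \ref{LG}--\ref{LT}. The contribution is at most
\[
C\eps_1t\,\cK^{1/2}\Big[\Big(\sum_{n\le N_*}W_n^{-2}\|\cM_0\av D^{-1}\Gamma^\alpha f\|_{L^2}^2\Big)^{1/2}+t^{3/2}\lambda\|f\|_{1,-2}+\eps_1t^{-10}\Big].
\]
We split the sum into three parts.
\begin{itemize}
\item The nonzero modes with $n\ge t^{9/10}$ give $O(\cK^{1/2})$.
\item The terms with $n\le t^{9/10}$ give $O(t^{-1/2}\mathsf B)$, by \eqref{R1}.
\item The zero modes with $n\ge t^{9/10}$ give $O(t^{3/2-13/8-9/20}\mathsf B)$, by \eqref{R2}.
\end{itemize}
In the same way, $t^{3/2}\lambda\|f\|_{1,-2}\lesssim t(t^{-2}+t^{-5/4-9/20})\mathsf B$. The bracket is therefore $O(\cK^{1/2}+t^{-1/2}\mathsf B)$, and the contribution is $O(\eps_1(t\cK+\mathsf B^2))$.

\textbf{Step 5: conclusion.} For small $\eps$ the previous steps give
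\[
t\partial_t\cE\le-\frac\eta2\cF-2t\cK+C\eps_1\big(\cF+t\cK+\eps_1^2t^{-10}\big)\le C\eps_1^3t^{-10}.
\]
Since $\eps_1^3=\eps^2$ and $\cE(1)\lesssim\eps^2$ by \eqref{init}, we obtain $\cE\lesssim\eps^2$. This completes the proof of Proposition \ref{Main}. \qed

\end{document}
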